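\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Empirical optimal transport in dimension four]{The limit law of the empirical quadratic transport cost in the critical dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the limit law of $\sqrt n\,\{W_2^2(\mu_n,\nu)-W_2^2(\mu,\nu)\}$, where $\mu_n$ is the empirical measure of $\mu$, for arbitrary compactly supported probability measures $\mu$ and $\nu$ on $\R^4$. The limit is the Gaussian supremum known from dimensions one to three, shifted by $\beta\int (f(x)g(y))^{-1/4}\,d\pi$. Here $\pi$ is an optimal plan, $f$ and $g$ are the densities of $\mu$ and $\nu$, taken to be infinite on the singular parts, and $\beta$ is a universal constant. No regularity is assumed of the measures, their supports or the plan. In particular, we characterize the pairs for which the plug-in estimator is asymptotically unbiased, and we solve the semi-discrete quadratic matching problem in $\R^4$ for every compactly supported law.
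\end{abstract}

\maketitle

\section{Introduction}

\subsection{The empirical transport cost}
For two measures of equal mass, write
\[
T(\mu,\nu):=W_2^2(\mu,\nu)=\min_\pi\int|x-y|^2\,d\pi(x,y),
\]
the minimum being over couplings. Let $\mu,\nu$ be compactly supported probability measures on $\R^d$, and let $\mu_n$ be the empirical measure of $n$ independent points with law $\mu$. We study
\[
\Delta_n:=\sqrt n\,\{T(\mu_n,\nu)-T(\mu,\nu)\}.
\]

Fix an optimal plan $\pi$. Call a convex function $\Phi:\R^d\to\R$ \emph{admissible} if $y\in\partial\Phi(x)$ for all $(x,y)\in\supp\pi$. The Kantorovich potentials are the functions $\varphi=|\cdot|^2-2\Phi$ with $\Phi$ admissible, restricted to $\supp\mu$. They form a set $S$ which does not depend on $\pi$ and is compact modulo constants. Let $\G$ be the centred Gaussian process with covariance $\mathrm{Cov}_\mu(\varphi,\varphi')$. Suprema over $S$ are taken along a countable uniformly dense subset.

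When $d\le3$, Hundrieser, Klatt, Munk and Staudt \cite{HKMS} proved that $\Delta_n$ converges in law to $\sup_S\G$. For finitely supported measures this goes back to Sommerfeld and Munk \cite{SM}. When $d\ge5$, the bias can be of order $n^{-2/d}$ (Manole and Niles-Weed \cite{MN}), and $\Delta_n$ then diverges. Del Barrio and Loubes \cite{dBL} obtained, under regularity assumptions and in every dimension, a central limit theorem for $\Delta_n-\E\Delta_n$, which leaves the bias undetermined. See \cite{survey} for a survey.

In dimension four the bias and the fluctuations have the same order, and the potentials need not lie in a Donsker class. The general estimate in the literature is $\E|\Delta_n|=O(\log n)$; see Fournier and Guillin \cite{FG} and Chizat et al.\ \cite{Chizat}. Bounds without the logarithm are known for regular transport maps \cite{MBNW}, and the low-dimensional theory applies when one of the supports is low-dimensional \cite{HKMS,HSM}. To our knowledge, neither the existence of a limit law for general $\mu,\nu$ nor its form was known. We settle both questions.

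\emph{From now on $d=4$.} Let $f(x)$ be the limit as $r\to0$ of $\mu(B(x,r))/|B(x,r)|$. It exists in $(0,\infty]$ for $\mu$-almost every $x$. It is the density of the absolutely continuous part of $\mu$, and it is infinite almost everywhere for the singular part. Define $g$ in the same way from $\nu$, and put
\[
\A:=\int\big(f(x)g(y)\big)^{-1/4}\,d\pi(x,y),\qquad \infty^{-1/4}:=0 .
\]
By the Cauchy--Schwarz inequality, $\A^2\le\int\sqrt f\int\sqrt g<\infty$.

\begin{theorem}\label{t:main}
There is a universal constant $\beta\in(0,\infty)$ such that, for all compactly supported probability measures $\mu,\nu$ on $\R^4$,
\[
\Delta_n\longrightarrow \sup_{\varphi\in S}\G(\varphi)+\beta\A\qquad\text{in law}.
\]
The limit is integrable, and $\E\Delta_n$ converges to its expectation.
\end{theorem}

\begin{corollary}\label{c:clt}
Suppose that $S$ consists of one function $\varphi$, up to constants. Then $\Delta_n$ converges in law to $N(\beta\A,\mathrm{Var}_\mu\varphi)$.
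\end{corollary}

The hypothesis holds, for example, if $\mu$ is equivalent to Lebesgue measure on a convex body.

\begin{remark}
(i) The low-dimensional limit $\sup_S\G$ remains valid if and only if $\A=0$. This means that $\pi$ moves no mass from the absolutely continuous part of $\mu$ to the absolutely continuous part of $\nu$. It is the case whenever $\mu$ or $\nu$ is singular, even with Hausdorff dimension four. It is never the case when both have densities.

(ii) The theorem applies to every optimal plan, so $\A$ does not depend on the choice of $\pi$.

(iii) We do not treat two samples, unbounded supports or other costs.
\end{remark}

\subsection{The matching problem}
When $\nu=\mu$, we are looking at the semi-discrete random matching problem. For the uniform law on a cube in dimension $d\ge3$, Goldman and Trevisan \cite{GT} proved that the rescaled mean cost converges. For non-uniform laws and exponents $p<d/2$, Barthe and Bordenave \cite{BB} and Dereich, Scheutzow and Schottstedt \cite{DSS} gave upper and lower asymptotic bounds proportional to $\int f^{1-p/d}$. The two bounds involve constants which were not shown there to agree. The quadratic cost in $\R^4$ is the endpoint $p=d/2$, where a random term appears.

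\begin{corollary}\label{c:null}
Let $\mu$ be a compactly supported probability measure on $\R^4$. Let $S$ be the set of functions on $\supp\mu$ such that $|\varphi(x)-\varphi(x')|\le|x-x'|^2$. Then
\[
\sqrt n\,W_2^2(\mu_n,\mu)\longrightarrow\beta\int\sqrt{f}\,dx+\sup_{\varphi\in S}\G(\varphi)\qquad\text{in law}.
\]
The supremum vanishes if any two points of $\supp\mu$ are joined by a rectifiable path in $\supp\mu$.
\end{corollary}

Thus $\beta$ is the constant of \cite{GT}. In the plane, asymptotics are known for regular densities on regular domains: see Ambrosio, Goldman and Trevisan \cite{AGT} for equal marginals, and Xu \cite{Xu} for distinct ones.

\subsection{Method}
Three ranges of scales have to be separated. Scales of order one produce the Gaussian supremum. Scales of order $n^{-1/4}$ produce $\beta\A$. Each of the roughly $\log n$ scales in between could a priori contribute a constant. We show that together they contribute nothing. Where the density of the measure is nearly constant, mass can be relayed in short steps, which is cheap for a quadratic cost. Where it is not, the moment of order $1/2$ of the density martingale drops by a fixed factor.

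The tools have known origins. We use Minty's coordinates \cite{Minty,AA} on the graph of $\partial\Phi$, and dyadic transport bounds as in \cite{DSS,FG}. The decay of the half moment is the mechanism of Kakutani's theorem on product measures. Problems with an absorbing boundary come from \cite{BB,FiG}, and the correction of mass defects in $H^{-1}$ from \cite{GT}. The gluing by a cut-off at a well-chosen scale is a classical device of homogenization.

The paper is arranged in the following way.
\begin{itemize}
\item Section \ref{s:minty}: reduction to a matching problem for a single measure.
\item Section \ref{s:meso}: the intermediate scales.
\item Section \ref{s:poisson}: the smallest scales, and the definition of $\beta$.
\item Sections \ref{s:lower} and \ref{s:upper}: lower and upper bounds in Theorem \ref{t:main}.
\item Section \ref{s:end}: Theorem \ref{t:main} and its corollaries.
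\end{itemize}

We write $a\lesssim b$ if $a\le Cb$, where $C$ is universal unless stated otherwise. Cubes are half-open. A cube $Q$ has side $\ell(Q)$ and volume $|Q|=\ell(Q)^4$. For a measure $\lambda$, we write $\lambda_Q$ for its normalized restriction to $Q$; terms with $\lambda(Q)=0$ are omitted from sums. The norm $\|\sigma\|$ of a signed measure is its total variation. Quadratic forms are identified with symmetric matrices. We use freely that $T$ is subadditive under sums of measures and that $T^{1/2}$ satisfies the triangle inequality.

\section{Minty coordinates}\label{s:minty}

Fix an admissible $\Phi$, with Legendre transform $\Phi^*$ and potential $\varphi$. We recall some standard facts \cite{Minty,AA}. Every $z\in\R^4$ can be written uniquely as $z=x(z)+y(z)$ with $y(z)\in\partial\Phi(x(z))$. The maps $x$ and $y$ are monotone and $1$-Lipschitz. Moreover $x=\nabla h$, where $h(z)=\Phi^*(y(z))+|x(z)|^2/2$ is the Moreau envelope of $\Phi^*$. Hence $H:=\nabla x$ exists almost everywhere, is symmetric, and satisfies $0\le H\le I$. We set
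\[
q_z:=H(z)(I-H(z)),\qquad 0\le q_z\le I/4 .
\]

Let $\lambda$ be the image of $\pi$ under $(x,y)\mapsto x+y$, and let $\rho$ be the density of its absolutely continuous part. Then $\pi$ is the image of $\lambda$ under $z\mapsto(x(z),y(z))$. We realize the sample as $x(Z_1),\dots,x(Z_n)$, where the $Z_i$ are independent with law $\lambda$, and we write $\lambda_n$ for the empirical measure of the $Z_i$. This construction is the same for all admissible $\Phi$. Define
\begin{gather*}
B(z,w):=2\{\Phi(x(z))+\Phi^*(y(w))-\langle x(z),y(w)\rangle\}\ge0,\\
\B_n=\B_n^\varphi:=\min_\gamma\int B\,d\gamma,
\end{gather*}
where $\gamma$ runs over the couplings of $\lambda_n$ and $\lambda$. Every coupling of $\mu_n$ and $\nu$ lifts to such a $\gamma$. Expanding $|x-y|^2$, we obtain
\begin{equation}\label{basic}
T(\mu_n,\nu)-T(\mu,\nu)=\int\varphi\,d(\mu_n-\mu)+\B_n .
\end{equation}

The equality $\Phi(x(z))+\Phi^*(y(z))=\langle x(z),y(z)\rangle$ gives
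\begin{align}
B(z,w)+B(w,z)&=2\langle x(z)-x(w),y(z)-y(w)\rangle\le\tfrac12|z-w|^2,\label{sym}\\
B(z,w)&=B(z,u)+B(u,w)+2\langle x(z)-x(u),y(u)-y(w)\rangle,\label{three}\\
B(z,w)&=2\{h(w)-h(z)-\langle x(z),w-z\rangle\}-|x(w)-x(z)|^2.\label{taylor}
\end{align}
It follows from \eqref{sym} and \eqref{three} that, for $0<\eta\le1$,
\begin{equation}\label{quasi}
B(z,w)\le B(z,u)+\eta|z-u|^2+2\eta^{-1}|u-w|^2 .
\end{equation}

\begin{lemma}\label{l:local}
Suppose that $x$ is differentiable at $z_0$.
\begin{enumerate}
\item[(i)] As $r\to0$, $r^{-2}B(z_0+ra,z_0+rb)\to q_{z_0}(a-b)$, locally uniformly in $(a,b)$.
\item[(ii)] If $\det q_{z_0}>0$, there is $K$ such that, for all small $r$, we have $B(z,w)\wedge B(w,z)\ge r^2$ whenever $|z-z_0|\le2r$ and $|w-z|\ge Kr$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), insert the second-order expansion of $h$ at $z_0$ in \eqref{taylor}.

For (ii), choose $\alpha>0$ with $\alpha I\le H(z_0)\le(1-\alpha)I$, and let $K=3/\alpha^2$. Let $e=(w-z)/|w-z|$. By monotonicity, for small $r$,
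\[
\langle x(w)-x(z),e\rangle\ge\langle x(z+Kre)-x(z),e\rangle\ge\alpha Kr/2 .
\]
Let $e'$ be the direction of $x(w)-x(z)$, and let $u=z+re'$. For small $r$ we have $\langle e',y(u)-y(z)\rangle\ge\alpha r/2$. By \eqref{three} and \eqref{sym},
\[
B(w,z)\ge2\langle x(w)-x(z),y(u)-y(z)\rangle-r^2/2\ge(\alpha^2K-1)r^2/2=r^2 .
\]
Exchanging the roles of $x$ and $y$ gives the bound for $B(z,w)$.
\end{proof}

\begin{lemma}\label{l:A}
For every admissible $\Phi$, we have $\A=\int\sqrt{\rho(z)}\,(\det q_z)^{1/4}dz$.
\end{lemma}

\begin{proof}
Let $N$ be a Lebesgue-null Borel set which carries the singular part of $\lambda$ and contains the points where $x$ is not differentiable. Let $G=\{z\notin N:\det q_z>0\}$. By the area formula, $x(N\cup\{\det H=0\})$ and $y(N\cup\{\det(I-H)=0\})$ are Lebesgue-null. Hence $f(x(z))g(y(z))=\infty$ for $\lambda$-almost every $z\notin G$.

Let $z\in G$. The fibre $x^{-1}(x(z))=x(z)+\partial\Phi(x(z))$ is convex, and $z$ is isolated in it because $H(z)$ is invertible. So the fibre is $\{z\}$. The restriction of $\mu$ to $x(G)$ is therefore the image of $\rho\mathbf 1_Gdz$ under an injective map. By the area formula, $f(x(z))=\rho(z)/\det H(z)$ almost everywhere on $G$. Likewise $g(y(z))=\rho(z)/\det(I-H(z))$. It remains to integrate against $\lambda$.
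\end{proof}

\section{Preliminary: the intermediate scales}\label{s:meso}

In this section $\lambda$ is any probability measure on $R=[0,1)^4$, and $\lambda_n$ is its empirical measure.

Let $\cT$ be the family of dyadic cubes $Q\subset R$ such that $\lambda(Q')/|Q'|\in[1/2,2]$ for every dyadic $Q'$ with $Q\subset Q'\subset R$. Let $\cS$ be the family of maximal dyadic cubes not in $\cT$, and let $\cE$ be their union. The parent $\widehat P$ of a cube $P\in\cS$ lies in $\cT$, so that $\lambda(P)\le32|P|$. Let $\cP_k$ be the partition of $R$ into the cubes of $\cS$ of side at least $2^{-k}$ and the cubes of $\cT$ of side $2^{-k}$. We put
\[
\lambda_n^{(k)}:=\sum_{P\in\cP_k}\lambda_n(P)\lambda_P .
\]

\begin{proposition}\label{p:meso}
If $t:=n2^{-4k}\ge1$, then $\sqrt n\,\E T(\lambda_n^{(k)},\lambda)\lesssim|\cE|+t^{-1/8}$.
\end{proposition}

\begin{proof}
Throughout the proof, $Q$ ranges over the cubes of $\cT$ of side larger than $2^{-k}$. Write $t_Q=n|Q|\ge16t$ and
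\[
\sigma_Q:=\sum_{Q'\text{ child of }Q}\lambda_n(Q')\lambda_{Q'}-\lambda_n(Q)\lambda_Q .
\]
Then $\lambda_n^{(k)}-\lambda=\sum_Q\sigma_Q$, each $\sigma_Q$ has total mass zero, and $\E\|\sigma_Q\|^2\lesssim|Q|/n$.

Let $c_0$ be a small universal constant. Call $Q$ \emph{regular} if all its children are in $\cT$ and $\|\sigma_Q\|\le c_0|Q|t_Q^{-1/4}$. Let $\sigma$ be the sum of the $\sigma_Q$ over regular cubes. For such a cube, $|d\sigma_Q/d\lambda|\le32c_0t_Q^{-1/4}$. These bounds form a geometric series along any chain of cubes, so $\lambda+\sigma$ is a probability measure if $c_0$ is small.

\emph{Step 1: irregular cubes.} The squared diameter of the smallest dyadic cube containing two points is a metric on $R$, and it dominates the squared Euclidean distance. The Kantorovich--Rubinstein theorem for this metric gives
\[
T(\lambda_n^{(k)},\lambda+\sigma)\lesssim\sum_{Q\text{ irregular}}\ell(Q)^2\|\sigma_Q\| .
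\]
The cubes with a child in $\cS$ contribute at most $Cn^{-1/2}|\cE|$ to the expectation. Any other cube contributes at most
\[
\ell(Q)^2\,\frac{\E\|\sigma_Q\|^2}{c_0|Q|t_Q^{-1/4}}\lesssim n^{-1/2}|Q|\,t_Q^{-1/4}.
\]
Summing, we obtain $\sqrt n\,\E T(\lambda_n^{(k)},\lambda+\sigma)\lesssim|\cE|+t^{-1/4}$.

\emph{Step 2: regular cubes.} By Kantorovich duality,
\begin{equation}\label{dual}
T(\lambda+\sigma,\lambda)=\sup\Big\{\int u\,d\sigma-\int v\,d\lambda\Big\},
\end{equation}
where $u,v$ are bounded Borel functions such that $u(z)-u(w)\le v(w)+|z-w|^2$ for all $z,w\in R$. In particular $v\ge0$. Write $u_P,v_P$ for averages with respect to $\lambda_P$. Averaging the constraint gives
\begin{equation}\label{haj}
|u_P-u_{P'}|\le v_P+v_{P'}+\operatorname{diam}(P\cup P')^2 .
\end{equation}

Let $N_Q\ge2$ be the power of two in $[t_Q^{1/8},2t_Q^{1/8})$. Partition $Q$ into the cubes of $\cS$ of side at least $\ell(Q)/N_Q$ and the cubes of $\cT$ of side $\ell(Q)/N_Q$. Call this partition $\cP(Q)$, and set
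\[
\Sigma_Q:=\ell(Q)^{-3}\sum_{P\in\cP(Q)}\ell(P)^3\{\ell(P)^2+v_{\widehat P}\}.
\]
Let $\tilde u$ be the function on $Q$ equal to $u_{\widehat P}$ on each $P\in\cP(Q)$. Apply \eqref{haj} to the parents of two adjacent cubes, and charge the squared diameter to the larger cube. This shows that the total variation of $\tilde u$ inside $Q$ is at most $C\ell(Q)^3\Sigma_Q$. By the $L^1$ Poincar\'e inequality, there is a number $c$ with $\int_Q|\tilde u-c|\,dz\lesssim|Q|\Sigma_Q$.

For $P\in\cP(Q)$ we have $\lambda(P)\le\lambda(\widehat P)\le32|P|$ and $\lambda(P)v_P\le\lambda(\widehat P)v_{\widehat P}$. So \eqref{haj} gives
\[
\sum_{P\in\cP(Q)}\lambda(P)|u_P-c|\lesssim\sum_{P\in\cP(Q)}|P|\{|u_{\widehat P}-c|+v_{\widehat P}+\ell(P)^2\}\lesssim|Q|\Sigma_Q .
\]
If $Q$ is regular, each child $Q'$ has mass at least $|Q|/32$. Hence $|u_{Q'}-c|\lesssim\Sigma_Q$, and
\begin{equation}\label{relay}
\int u\,d\sigma_Q\lesssim\|\sigma_Q\|\Sigma_Q .
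\end{equation}

Consider the terms of $\Sigma_Q$ which involve $v$. We have
\[
\ell(P)^3v_{\widehat P}\lesssim\ell(P)^{-1}\int_{\widehat P}v\,d\lambda,\qquad
\sum_{P\in\cP(Q)}\ell(P)^{-1}\mathbf 1_{\widehat P}\lesssim N_Q/\ell(Q).
\]
So these terms contribute at most $Cc_0t_Q^{-1/8}\int_Qv\,d\lambda$ to \eqref{relay}. If $c_0$ is small, their sum over all regular cubes is at most $\int v\,d\lambda$, and it is absorbed in \eqref{dual}. The other terms do not depend on $(u,v)$. Since $\E\|\sigma_Q\|\lesssim\ell(Q)^2n^{-1/2}$, they give
\[
\sqrt n\,\E T(\lambda+\sigma,\lambda)\lesssim\sum_Q\sum_{P\in\cP(Q)}|P|\frac{\ell(P)}{\ell(Q)}
\lesssim\sum_Q\frac{|Q|}{N_Q}+\sum_{P\in\cS}|P|\lesssim t^{-1/8}+|\cE| .
\]
The triangle inequality completes the proof.
\end{proof}

We deduce the a priori estimate needed in the rest of the paper.

\begin{corollary}\label{c:apriori}
If $\lambda$ is a probability measure on a cube of side $\ell$, then $\E T(\lambda_n,\lambda)\lesssim\ell^2n^{-1/2}$. Consequently, for all probability measures $\mu',\nu'$ on a ball of radius $D$,
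\begin{equation}\label{apriori}
0\le e_n(\mu',\nu'):=\E T(\mu'_n,\nu')-T(\mu',\nu')\lesssim D^2n^{-1/2}.
\end{equation}
\end{corollary}

\begin{proof}
Let $K$ be the supremum of $\sqrt m\,\E T(\lambda_m,\lambda)$ over $m\le n$ and over all $\lambda$ on $R$. It is finite. For $m\le n$, choose $k$ with $m2^{-4k}\in[1,16)$, and couple $\lambda_m$ with $\lambda_m^{(k)}$ inside each cube of $\cP_k$.

The cubes of $\cT$ cost at most $C2^{-2k}\lesssim m^{-1/2}$ in all. Given their number, the points in a cube $P\in\cS$ are independent with law $\lambda_P$. By scaling and Jensen's inequality, $P$ costs at most $Km^{-1/2}\sqrt{|P|\lambda(P)}$ on average.

Let $\theta=2\sqrt2/3<1$. For $s\notin[1/2,2]$ we have $\sqrt s\le\theta(1+s)/2$. Therefore
\[
\sum_{P\in\cS}\sqrt{|P|\lambda(P)}\le\frac\theta2\sum_{P\in\cS}\{|P|+\lambda(P)\}\le\theta .
\]
Together with Proposition \ref{p:meso}, this gives $K^{1/2}\le(\theta K+C)^{1/2}+C$. So $K$ is bounded independently of $n$. Finally, \eqref{apriori} follows from \eqref{basic} and \eqref{sym}.
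\end{proof}

\section{Preliminary: two Poisson problems}\label{s:poisson}

Let $q$ be a positive definite quadratic form, and let $T_q$ be the transport cost for $q(a-b)$. Let $U$ be a parallelepiped, and put $\varpi_U(a)=\frac12\inf_{b\notin U}q(a-b)$. For finite measures $\alpha,\alpha'$ restricted to $U$, define
\[
D_q(U;\alpha,\alpha'):=\inf_\gamma\Big\{\int q(a-b)\,d\gamma+\int\varpi_U\,d(\alpha-\gamma_1)+\int\varpi_U\,d(\alpha'-\gamma_2)\Big\}.
\]
The infimum is over measures $\gamma$ on $U\times U$ whose marginals satisfy $\gamma_1\le\alpha$ and $\gamma_2\le\alpha'$. This functional is continuous in $q$. As a function of $\alpha$ or of $\alpha'$, it is Lipschitz for the total variation norm, with constant $\sup\varpi_U$.

Let $\xi$ be a Poisson process of unit intensity. For $\Lambda=[0,L)^4$ and $\kappa=\xi(\Lambda)/|\Lambda|$, set
\[
d_q(L):=L^{-4}\,\E D_q(\Lambda;\xi,\Leb),\qquad
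c_q(L):=L^{-4}\,\E T_q(\xi|_\Lambda,\kappa\Leb|_\Lambda).
\]
The function $c_q$ is continuous. By Corollary \ref{c:apriori}, it is bounded uniformly over $L>0$ and $q\le2I$.

\begin{proposition}\label{p:poisson}
There is $\beta\in(0,\infty]$ such that, for every positive definite $q$,
\[
\limsup_{L\to\infty}c_q(L)\le\beta(\det q)^{1/4}=\lim_{L\to\infty}d_q(L)=\sup_Ld_q(L).
\]
\end{proposition}

We will see in Section \ref{s:lower} that $\beta$ is finite.

\begin{proof}
\emph{Step 1: the limit of $d_q$.} Let $U_i$ be disjoint parallelepipeds in $U$. Given a competitor $\gamma$ for $U$, keep only the pairs which lie in the same $U_i$. A discarded pair $(a,b)$ is now charged at most $\frac12q(a-b)$ at each end. Since $\varpi_{U_i}\le\varpi_U$, we obtain $D_q(U;\cdot)\ge\sum_iD_q(U_i;\cdot)$.

A large dilate of any parallelepiped can be almost filled with disjoint translates of any other. So $\E D_I(sU;\xi,\Leb)/|sU|$ converges, as $s\to\infty$, to
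\[
\beta:=\sup_{U'}\E D_I(U';\xi,\Leb)/|U'|>0,
\]
whatever $U$ is. A volume-preserving linear map turns $q$ into $(\det q)^{1/4}I$. This proves the two equalities.

For the inequality we may assume that $\beta_q:=\beta(\det q)^{1/4}$ is finite. In the rest of the proof, constants may depend on $q$.

\emph{Step 2: subadditivity.} For a function $F$ on a cube $\Lambda$, let
\[
\|F\|_*:=\sup\Big\{\int_\Lambda F\psi:\ \int_\Lambda\psi=0,\ \|\nabla\psi\|_{L^2(\Lambda)}\le1\Big\}.
\]
This is a Hilbertian seminorm which vanishes on constants. If $m\ge0$ has mean $\kappa>0$ on $\Lambda$, Peyre's inequality \cite{Peyre} states that
\begin{equation}\label{peyre}
T(m\Leb,\kappa\Leb)\le4\kappa^{-1}\|m\|_*^2 .
\end{equation}
We use it on the event $\{\kappa\ge1/2\}$. On a cube of side $L$, the complementary event contributes $O(L^2e^{-cL^4})$ to $c_q(L)$.

The Sobolev inequality $\|\psi\|_4\lesssim\|\nabla\psi\|_2$ gives $\|\mathbf 1_P\|_*\lesssim|P|^{3/4}$. Hence, for independent centred variables $\zeta_P$,
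\begin{equation}\label{noise}
\E\Big\|\sum_P\zeta_P\mathbf 1_P\Big\|_*^2\lesssim\sum_P|P|^{3/2}\,\E\zeta_P^2 .
\end{equation}

Divide a cube of side $jL$ into $j^4$ cubes of side $L\ge1$, and solve the problem in each. The resulting density is corrected by \eqref{peyre} and \eqref{noise}. We get $c_q(jL)^{1/2}\le c_q(L)^{1/2}+C/L$. Since $c_q$ is continuous, it follows that
\[
\limsup_{L'\to\infty}c_q(L')^{1/2}\le c_q(L)^{1/2}+C/L .
\]
It is therefore enough to find, for every small $\delta>0$, arbitrarily large $L$ with
\begin{equation}\label{goal}
c_q(L)^{1/2}\le(\beta_q+C\delta)^{1/2}+C\delta^{1/2}.
\end{equation}

\emph{Step 3: choice of a scale.} Fix an integer $J\ge\delta^{-3}$ and a power of two $M\ge\delta^{-3}$. Let $\Lambda^*$ be a cube whose side is a very large power of two. Choose measurably a competitor $\gamma$ whose cost is at most $D_q(\Lambda^*;\xi,\Leb)+1$. Its expected cost is at most $\beta_q|\Lambda^*|+1$.

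Let $\gamma^\tau$ be the restriction of $\gamma$ to $\{|a-b|\le\tau\}$. Let $\omega(\tau)$ be the expected mass which $(\xi-\gamma_1^\tau)+(\Leb-\gamma_2^\tau)$ gives to the points of $\Lambda^*$ at distance more than $\tau$ from $\partial\Lambda^*$. Such mass is either matched at distance more than $\tau$, or unmatched at distance more than $\tau$ from the boundary. Hence $\sum_\tau\tau^2\omega(\tau)\lesssim|\Lambda^*|$, the sum being over powers of two. By taking $\Lambda^*$ large, we can therefore find an arbitrarily large power of two $\tau$ such that
\begin{equation}\label{long}
M^J\tau\le\ell(\Lambda^*),\qquad(M^J\tau)^2\,\omega(\tau)\le\delta|\Lambda^*| .
\end{equation}

Write $\gamma^\tau(da,db)=\Gamma_b(da)\,db$, and put
\[
V(b)=\int(a-b)\,\Gamma_b(da),\quad e(b)=\int|a-b|^2\,\Gamma_b(da),\quad p(b)=1-\Gamma_b(\R^4).
\]
Then $0\le p\le1$, $|V|\le\tau$, $|V|^2\le e$ and $\E\int e\lesssim|\Lambda^*|$. Let $V_i$ be obtained by averaging $V$ over the cubes of side $M^i\tau$ of the grid of $\Lambda^*$. The differences $V_{i-1}-V_i$ are orthogonal. So there is $1\le i\le J$ with
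\begin{equation}\label{drift}
\E\|V_{i-1}-V_i\|_2^2\lesssim|\Lambda^*|/J .
\end{equation}
We take $L=M^i\tau$. Note that $\tau\le L/M\le\delta^3L$.

\emph{Step 4: gluing.} Let $\Lambda$ be a cube of side $L$ of the grid, and let $\bar V$ be the value of $V_i$ on it. Let $\chi:\R^4\to[0,1]$ be smooth, equal to $0$ outside $\Lambda$ and within $\delta L$ of $\partial\Lambda$, and equal to $1$ in $\Lambda$ beyond $2\delta L$ from $\partial\Lambda$. We require $|\nabla\chi|\lesssim(\delta L)^{-1}$ and $|\nabla^2\chi|\lesssim(\delta L)^{-2}$. We transport $\xi|_\Lambda$ in three parts.
\begin{enumerate}
\item[(a)] The part $\chi\gamma_1^\tau$ follows $\chi(a)\gamma^\tau(da,db)$, but is delivered to $b+\bar V$ instead of $b$.
\item[(b)] The part $\chi(\xi-\gamma_1^\tau)$ is spread uniformly over $\Lambda$.
\item[(c)] The part $(1-\chi)\xi$ is spread uniformly inside each unit cube $P\subset\Lambda$.
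\end{enumerate}
In (a), both $b$ and $b+\bar V$ lie in $\Lambda$. Since $\int_\Lambda V=|\Lambda|\bar V$ and $\gamma_2^\tau(\Lambda)\le|\Lambda|$, the cost of (a) is at most
\[
\int_{b\in\Lambda}q(a-b-\bar V)\,d\gamma^\tau\le\int_{b\in\Lambda}q(a-b)\,d\gamma^\tau .
\]
Summed over $\Lambda$, the expected cost of (b) is at most $C\delta|\Lambda^*|$ by \eqref{long}. The same bound holds for (c), because $\int_\Lambda(1-\chi)\lesssim\delta|\Lambda|$. So the total expected cost is at most $(\beta_q+C\delta)|\Lambda^*|$.

Let $m_a$ and $m_c$ be the densities delivered by (a) and (c). Part (b) delivers a constant density. Thus the total density $m$ satisfies
\[
\|m\|_*\le\|m_a-\chi\|_*+\|m_c-(1-\chi)\|_* .
\]

The function $m_c-(1-\chi)$ is the sum of two terms. One is $\sum_P\zeta_P\mathbf 1_P$, with independent centred $\zeta_P$ and $\sum_P\E\zeta_P^2\lesssim\delta|\Lambda|$. The other is deterministic, is bounded by $C/(\delta L)$, and has mean zero on each unit cube. By \eqref{noise} and the Poincar\'e inequality on unit cubes,
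\[
\E\|m_c-(1-\chi)\|_*^2\lesssim\delta|\Lambda| .
\]

Next let
\[
F(b):=m_a(b+\bar V)-\chi(b+\bar V)=\int\chi(a)\,\Gamma_b(da)-\chi(b+\bar V).
\]
This function vanishes outside the set $\Lambda^\circ$ of points of $\Lambda$ at distance at least $\delta L/2$ from $\partial\Lambda$. On $\Lambda^\circ$, Taylor's formula at $b$ gives
\[
F=\nabla\chi\cdot(V-V_{i-1})+\nabla\chi\cdot(V_{i-1}-\bar V)+O(p)+O\Big(\frac{\tau(\sqrt e+|\bar V|)}{\delta^2L^2}\Big).
\]
We integrate this against $\tilde\psi:=\psi(\cdot+\bar V)$, where $\psi$ is a test function for $\|\cdot\|_*$. Recall that $\|\psi\|_2\lesssim L$. For the last three terms we use the Cauchy--Schwarz inequality. For the first, note that $V-V_{i-1}$ has mean zero on each grid cube of side $L/M$. Those of these cubes which meet $\Lambda^\circ$ stay in $\Lambda$ when translated by $\bar V$. On them we apply the Poincar\'e inequality to $\tilde\psi\nabla\chi$, whose gradient has $L^2$ norm at most $C/(\delta^2L)$. Altogether,
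\[
\|m_a-\chi\|_*^2\lesssim\frac1{M^2\delta^4}\int_\Lambda e+\frac1{\delta^2}\int_\Lambda|V_{i-1}-V_i|^2+L^2\int_{\Lambda^\circ}p .
\]

By \eqref{long}, \eqref{drift} and the choice of $M$ and $J$, we get $\sum_\Lambda\E\|m\|_*^2\lesssim\delta|\Lambda^*|$. We now apply \eqref{peyre} and the triangle inequality in each $\Lambda$, and average over the cubes $\Lambda$. This gives \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{t:main}: lower bound}\label{s:lower}

We return to the notation of Section \ref{s:minty}.

\begin{proposition}\label{p:lower}
For every $\varphi\in S$ and every $a<\beta\A$, we have $\PP(\sqrt n\,\B_n^\varphi\le a)\to0$.
\end{proposition}

\begin{proof}
We may assume $\A>0$. Fix $t\ge1$ and $\varepsilon>0$. Let $r=2^{-k}$ be such that $nr^4\in[t,16t)$. It suffices to argue along subsequences for which $nr^4$ converges, say to $t'$.

For a dyadic cube $Q$ of side $r$, let $q_Q$ be the Lebesgue average of $q_z$ over $Q$. Call $Q$ \emph{good} if $q_Q$ is positive definite and
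\[
B(z,w)\wedge B(w,z)\ge\min\{q_Q(z-w),r^2\}-\varepsilon r^2\qquad\text{for all }z\in Q,\ w\in\R^4 .
\]
By Lemma \ref{l:local} and Lebesgue's differentiation theorem, almost every $z_0$ with $\det q_{z_0}>0$ lies in a good cube for all large $n$.

Let $Q$ be good and $z\in Q$. If $w\in Q$, the minimum above equals $q_Q(z-w)$, because $q_Q\le I/4$. If $w\notin Q$, the minimum is at least $2\varpi_Q(z)$. Take any coupling of $\lambda_n$ and $\lambda$, and keep only the pairs which lie in the same good cube. Each of the other pairs can pay the charge $\varpi$ at both of its ends, up to $\varepsilon r^2$. Therefore
\begin{equation}\label{Yn}
\B_n\ge Y_n-\varepsilon r^2,\qquad Y_n:=\sum_{Q\text{ good}}D_{q_Q}(Q;\lambda_n,\lambda).
\end{equation}
Moving one sample point changes $Y_n$ by at most $r^2/n$. By the Efron--Stein inequality, $\mathrm{Var}(\sqrt n\,Y_n)\le r^4\to0$.

It remains to estimate $\E Y_n$. Let $z_0$ be a typical point with $\rho(z_0)>0$ and $\det q_{z_0}>0$, and let $Q$ be its cube. Map $Q$ onto $[0,L)^4$ by a homothety, where $L^4=t'\rho(z_0)$. By Lebesgue's theorem, the image of $n\lambda|_Q$ converges in total variation to Lebesgue measure. The law of the image of $n\lambda_n|_Q$ then converges in total variation to that of the Poisson process. Also $q_Q\to q_{z_0}$. Under this change of scale, $D$ is multiplied by $nL^2/r^2$. Hence
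\[
\liminf_n\frac{\sqrt n\,\E D_{q_Q}(Q;\lambda_n,\lambda)}{|Q|}\ge\sqrt{\rho(z_0)}\;d_{q_{z_0}}(L).
\]
By Fatou's lemma,
\[
\liminf_n\sqrt n\,\E Y_n\ge\int_{\{\det q_z>0\}}\sqrt{\rho(z)}\inf_{L^4\ge t\rho(z)}d_{q_z}(L)\,dz .
\]
By Proposition \ref{p:poisson} and Lemma \ref{l:A}, the right-hand side increases to $\beta\A$ as $t\to\infty$. Since $\sqrt n\,r^2\le4\sqrt t$, we conclude from \eqref{Yn} by taking first $t$ large and then $\varepsilon$ small.
\end{proof}

Take $\mu=\nu$ uniform on the unit cube, so that $\A=1$. By \eqref{basic} and \eqref{apriori}, $\sqrt n\,\E\B_n$ is bounded. Proposition \ref{p:lower} then shows that $\beta<\infty$.

\section{Proof of Theorem \ref{t:main}: upper bound}\label{s:upper}

We fix one admissible $\Phi$. We first treat a single cube, with an error term which measures how much the density varies in it. For a dyadic cube $R$ with $\lambda(R)>0$, let $\cE_R$ be the union of the dyadic cubes $Q\subset R$ such that
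\[
\frac{\lambda(Q)/|Q|}{\lambda(R)/|R|}\notin[1/2,2].
\]

\begin{lemma}\label{l:cube}
Suppose that $\lambda(R)=1$. For $0<\eta\le1$,
\[
\limsup_n\sqrt n\,e_n(\mu,\nu)\le\beta\int\sqrt{\rho(z)}\,\det(q_z+\eta I)^{1/4}dz+\frac{C\,|\cE_R|}{\eta\,|R|^{1/2}} .
\]
\end{lemma}

\begin{proof}
By translation and scaling we may take $R=[0,1)^4$, and we use the notation of Section \ref{s:meso}. Then $\cE_R=\cE$. Choose $r=2^{-k}$ and $t'\in[t,16t]$ as in the proof of Proposition \ref{p:lower}.

In each cube $P\in\cP_k$, couple $\lambda_n|_P$ with $\lambda_n(P)\lambda_P$ optimally for the cost $B(z,w)+\eta|z-w|^2$. Call the resulting cost $C_P$. Compose these couplings with an optimal coupling of $\lambda_n^{(k)}$ and $\lambda$. By \eqref{basic} and \eqref{quasi},
\[
e_n(\mu,\nu)=\E\B_n\le\sum_{P\in\cP_k}\E C_P+2\eta^{-1}\,\E T(\lambda_n^{(k)},\lambda).
\]
By Proposition \ref{p:meso}, the last term is at most $C\eta^{-1}n^{-1/2}(|\cE|+t^{-1/8})$. By \eqref{sym} and Corollary \ref{c:apriori}, the cubes of $\cS$ contribute at most
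\[
Cn^{-1/2}\sum_{P\in\cS}\sqrt{|P|\lambda(P)}\lesssim n^{-1/2}|\cE| .
\]

For the cubes $P\in\cP_k\cap\cT$ we have the crude bound $\sqrt n\,\E C_P/|P|\lesssim\sqrt t$. A point of $\cE$ lies in no such cube when $n$ is large. Let $z_0$ be a typical point of $R\setminus\cE$, so that $\rho(z_0)\in[1/2,2]$, and let $P$ be its cube. Rescale $P$ as in the proof of Proposition \ref{p:lower}. By Lemma \ref{l:local}(i), the rescaled cost converges uniformly to the form $q_{z_0}+\eta I$. The number of points in $P$ is bounded in $L^2$. Therefore
\[
\frac{\sqrt n\,\E C_P}{|P|}\longrightarrow\sqrt{\rho(z_0)}\;c_{q_{z_0}+\eta I}\big((t'\rho(z_0))^{1/4}\big).
\]
By dominated convergence, we obtain
\begin{multline*}
\limsup_n\sqrt n\,e_n(\mu,\nu)\\
\le\int_{R\setminus\cE}\sqrt{\rho(z)}\sup_{L^4\ge t/2}c_{q_z+\eta I}(L)\,dz+C\eta^{-1}(|\cE|+t^{-1/8}).
\end{multline*}
Let $t\to\infty$, and use Proposition \ref{p:poisson} and the boundedness of $c_q$.
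\end{proof}

\begin{proposition}\label{p:upper}
We have $\limsup_n\E\Delta_n\le\E\sup_S\G+\beta\A$.
\end{proposition}

\begin{proof}
Fix $j\ge0$ and $0<\varepsilon<1/2$. Let $R$ range over the finitely many dyadic cubes of side $2^{-j}$ with $m_R:=\lambda(R)>0$. Let $\mu^R$ and $\nu^R$ be the images of $\lambda_R$ under $x$ and $y$. A restriction of an optimal plan is optimal, so $\sum_Rm_RT(\mu^R,\nu^R)=T(\mu,\nu)$.

Let $N_R$ be the number of $Z_i$ in $R$, and let $\hat\mu^R$ be the empirical measure of the corresponding points $x(Z_i)$. Outside an event of exponentially small probability, which we may ignore, $N_R\ge(1-\varepsilon)nm_R$ for all $R$. We can then write
\[
N_R/n=(1-\varepsilon)m_R+\varepsilon\tilde m_R,\qquad\tilde m_R\ge0 .
\]
Put $\tilde\mu=\sum_R\tilde m_R\mu^R$. Decomposing an optimal plan from $\tilde\mu$ to $\nu$, we find probability measures $\tilde\nu^R$, depending only on the counts $(N_R)$, such that
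\[
\nu=\sum_R\tilde m_R\tilde\nu^R,\qquad T(\tilde\mu,\nu)=\sum_R\tilde m_RT(\mu^R,\tilde\nu^R).
\]
By subadditivity,
\[
T(\mu_n,\nu)\le(1-\varepsilon)\sum_Rm_RT(\hat\mu^R,\nu^R)+\varepsilon\sum_R\tilde m_RT(\hat\mu^R,\tilde\nu^R).
\]
Take the conditional expectation given the counts, and apply \eqref{apriori} to the second sum. With $C'$ depending only on the supports of $\mu$ and $\nu$, we get
\begin{multline}\label{split}
\E[T(\mu_n,\nu)\mid(N_R)]-T(\mu,\nu)\le(1-\varepsilon)\sum_Rm_R\,e_{N_R}(\mu^R,\nu^R)\\
+\varepsilon\{T(\tilde\mu,\nu)-T(\mu,\nu)\}+\varepsilon C'\max_RN_R^{-1/2}.
\end{multline}

\emph{The middle term.} We use the envelope argument of \cite{SM,HKMS}. Let $K$ be a closed ball centred at $0$, of radius $D$, whose interior contains both supports. For $\mu'$ carried by $\supp\mu$, duality gives
\[
T(\mu',\nu)=\max_\Phi\Big\{\int\varphi\,d\mu'+\int\min_{x\in K}\big(|x-y|^2-\varphi(x)\big)\,d\nu(y)\Big\},
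\]
where $\varphi=|\cdot|^2-2\Phi$ and $\Phi$ ranges over the convex $D$-Lipschitz functions vanishing at $0$. This set is compact for uniform convergence on $K$, and the expression in braces is continuous. For $\mu'=\mu$, the maximizers are admissible. Therefore
\[
T(\tilde\mu,\nu)-T(\mu,\nu)\le\sup_{\varphi\in S}\int\varphi\,d(\tilde\mu-\mu)+o(\|\tilde\mu-\mu\|).
\]
Now $\varepsilon(\tilde\mu-\mu)=\sum_R(N_R/n-m_R)\mu^R$, and $\sqrt n(N_R/n-m_R)$ is bounded in $L^2$. Let $\G_\lambda$ be the centred Gaussian process with covariance $\mathrm{Cov}_\lambda$, and realize $\G(\varphi)$ as $\G_\lambda(\varphi\circ x)$. By the central limit theorem, $\sqrt n$ times the expectation of the middle term has upper limit at most
\[
\E\sup_{\varphi\in S}\sum_R\G_\lambda(\mathbf 1_R)\int\varphi\,d\mu^R\le\E\sup_S\G .
\]
The last step is Jensen's inequality, since the sum is the conditional expectation of $\G(\varphi)$ given the variables $\G_\lambda(\mathbf 1_R)$.

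\emph{The first term.} Multiply \eqref{split} by $\sqrt n$, take expectations, and let $n\to\infty$ and then $\varepsilon\to0$. We obtain
\[
\limsup_n\E\Delta_n\le\E\sup_S\G+\sum_R\sqrt{m_R}\,\limsup_N\sqrt N\,e_N(\mu^R,\nu^R).
\]
The function $\Phi$ is admissible for each pair $(\mu^R,\nu^R)$. Let $\rho_j$ be the function equal to $\lambda(R)/|R|$ on each dyadic cube $R$ of side $2^{-j}$. By Lemma \ref{l:cube}, the last sum is at most
\[
\beta\int\sqrt\rho\,\det(q_z+\eta I)^{1/4}dz+\frac C\eta\int\sqrt{\rho_j}\;\mathbf 1_{\bigcup_R\cE_R}\,dz .
\]
We know that $\rho_j\to\rho$ almost everywhere. Where $\rho>0$, the indicator vanishes for large $j$. Where $\rho=0$, the factor $\sqrt{\rho_j}$ tends to $0$. The integrands are bounded in $L^2$ and supported in a fixed bounded set, so the second integral tends to $0$ as $j\to\infty$. Finally let $\eta\to0$ and use Lemma \ref{l:A}.
\end{proof}

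\section{Proof of Theorem \ref{t:main} and of its corollaries}\label{s:end}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $S_0\subset S$ be finite and non-empty, and put
\[
M_n:=\max_{\varphi\in S_0}\sqrt n\int\varphi\,d(\mu_n-\mu).
\]
Then $M_n$ converges to $\max_{S_0}\G$ in law, and the expectations converge. By \eqref{basic},
\[
\Delta_n-M_n=\min_{\varphi\in S_0}\sqrt n\,\B_n^\varphi\ge0 .
\]
In view of \eqref{apriori}, $\E\max_{S_0}\G$ is bounded independently of $S_0$. So $\sup_S\G$ is integrable.

By Proposition \ref{p:lower}, the negative part of $\Delta_n-M_n-\beta\A$ tends to $0$ in probability. It is bounded by $\beta\A$, so it tends to $0$ in $L^1$. Proposition \ref{p:upper} now yields
\[
\limsup_n\E|\Delta_n-M_n-\beta\A|\le\E\sup_S\G-\E\max_{S_0}\G .
\]
As $S_0$ increases to a countable dense subset of $S$, $\max_{S_0}\G$ converges to $\sup_S\G$ in $L^1$, and the right-hand side tends to $0$. This proves the convergence in law and the convergence of expectations.
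\end{proof}

\begin{proof}[Proof of the corollaries]
Corollary \ref{c:clt} is immediate, since $\G$ vanishes on constants.

If $\nu=\mu$, the plan $\pi$ is carried by the diagonal, so $\A=\int f^{-1/2}d\mu=\int\sqrt f\,dx$. In terms of $\varphi$, the inequality $\Phi(x')\ge\Phi(x)+\langle x,x'-x\rangle$ reads $\varphi(x')-\varphi(x)\le|x'-x|^2$. So every potential satisfies the condition of Corollary \ref{c:null}. Conversely, if $\varphi$ satisfies it on $\supp\mu$, the supremum of these affine functions of $x'$ over $x\in\supp\mu$ is an admissible $\Phi$ with potential $\varphi$. Finally, such a function is constant along any rectifiable path in $\supp\mu$, as one sees by subdividing the path.
\end{proof}

\end{document}
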